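# The strength of the permanent, with a lower bound for the determinant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the $n\times n$ permanent has strength exactly $n$ in every characteristic other than two. This follows from a computation of the dimensions of all permanental varieties. In particular, the singular locus of the permanent has codimension $2n$, and the maximal permanents of a generic $k\times(k+1)$ matrix define a reduced complete intersection. For the determinant, we use the local cohomology of its singular locus to show that the strength exceeds $\sqrt n$, even when the factors are arbitrary holomorphic germs. The hafnian and other examples are treated in the last section.

## 1. Introduction

Let $X=(x_{ij})$ be a generic $n\times n$ matrix over an algebraically closed field $\Bbbk$, with $n\ge2$. Expansion along the first row writes its permanent as a sum of $n$ products:
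$$\operatorname{per}_n=\sum_{j=1}^n x_{1j}\operatorname{per}X(1|j),$$
where $X(1|j)$ is obtained by deleting row $1$ and column $j$. The determinant has the same expansion, with signs. This paper asks whether fewer products can suffice.

**Definition.** The *strength* $\operatorname{str}(f)$ of a form $f$ of degree at least two is the least $r$ such that
$$f=g_1h_1+\dots+g_rh_r$$
for forms $g_i,h_i$ of positive degree.

This invariant was introduced by Schmidt [Sch] and, with a shift by one, by Ananyan–Hochster [AH]. Let $\operatorname{Sing}(f)$ be the common zero locus of $f$ and its first partial derivatives in affine space. The basic lower bound is
$$\operatorname{codim}\operatorname{Sing}(f)\le 2\operatorname{str}(f).\tag{0.1}$$
For the permanent, the difficulty is to compute the left-hand side. For the determinant, the left-hand side is $4$ for every $n$, so a finer invariant is needed.

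**The permanent.** Our main result is that row expansion is optimal.

**Theorem A.** *If $\operatorname{char}\Bbbk\ne2$, then $\operatorname{str}(\operatorname{per}_n)=n$ for all $n\geq 2$. Moreover, $\operatorname{per}_n$ is not a limit of forms of smaller strength.*

We deduce this from a statement about all permanental varieties. Write $M_{m,n}$ for the space of $m\times n$ matrices, and set
$$P_{m,n,r}=\{A\in M_{m,n}\mid\text{all }(r+1)\times(r+1)\text{ subpermanents of }A\text{ vanish}\}.$$

**Theorem B.** *Assume $\operatorname{char}\Bbbk\neq2$, and let $0\le r<m\le n$ with $r\le n-2$. Then*
$$\dim P_{m,n,r}=rn.$$

The condition $r\le n-2$ excludes only the case $m=n=r+1$, where the variety is a hypersurface.

**Corollary C.** *Assume $\operatorname{char}\Bbbk\ne2$.*

1. *The locus $\operatorname{Sing}(\operatorname{per}_n)$ has codimension $2n$ in $M_{n,n}$.*
2. *The $k+1$ maximal permanents of a generic $k\times(k+1)$ matrix form a regular sequence and generate a radical ideal.*

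The problem of finding the codimension in (1) goes back to von zur Gathen [vzG], who proved that it is at least $5$ for $n\ge3$. Its values for $n=3,4$ were used in [ABV]. The best general bound known to us is that of Boralevi–Carlini–Michałek–Ventura [BCMV], who used torus actions to raise $5$ to $6$ for $n\ge 6$. Through (0.1), this gives only $\operatorname{str}(\operatorname{per}_n)\geq3$. They also conjectured the complete intersection statement in (2) and proved it for $k\le4$.

The ideals of $2\times2$ and $3\times3$ subpermanents were studied by Laubenbacher–Swanson [LS] and Kirkup [Ki]. For *linear* subspaces of $P_{n,n,r}$, the bound $rn$ is due to Guterman–Meshulam–Spiridonov [GMS].

**The determinant.** Here row expansion is not always optimal: Lampert–Moshkovitz [LM] wrote $\det_4$ as a sum of three products. Chen–Zhao [CZ] proved by a Chern class argument that $\operatorname{str}(\det_p)=p$ for primes $p$. Using bounds on gaps between primes, they deduced $\operatorname{str}(\det_n)\ge(1-o(1))n^{0.475}$. We improve the exponent and remove the homogeneity of the factors.

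**Theorem D.** *Let $\Bbbk=\mathbb C$. Suppose that $\det_n=\sum_{i=1}^rg_ih_i$, where $g_i,h_i$ are germs of holomorphic functions vanishing at the zero matrix. Then $n\le r(r-1)$. In particular, $\operatorname{str}(\det_n)>\sqrt n$ for all $n\ge2$.*

This is a partial result: we do not determine $\operatorname{str}(\det_n)$ in general, and the method of [CZ] gives more when $n$ is slightly larger than a prime. Theorem D follows from a set-theoretic statement. Let $\Sigma_n=\operatorname{Sing}(\det_n)$ be the variety of complex $n\times n$ matrices of rank at most $n-2$.

**Theorem E.** *Suppose that $c$ holomorphic germs vanish at $0\in M_{n,n}$ and that their common zero set is contained in $\Sigma_n$. Then $n\le (c-1)^2/4$.*

The proof compares the local cohomology of the two sets. Although $\Sigma_n$ has codimension $4$, its local cohomological dimension is $2n$, while that of the zero set is at most $c$.

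**Outline.** Section 2 collects a dimension estimate and the facts on perverse sheaves that we need. Section 3 treats the permanent: §3 derives two identities for bordered matrices, §4 proves Theorem B, and §5 proves Corollary C and Theorem A. Section 4, which is independent of Section 3, proves Theorems E and D in §8. Section 5 computes the strength of the hafnian and discusses the hypotheses.

## 2. Preliminaries

### §1. Singular loci and families of cones

Suppose $f=\sum_{i=1}^r g_ih_i$, with all factors vanishing at the origin. By the product rule,
$$0\in V(g_1,\dots,g_r,h_1,\dots,h_r)\subseteq\operatorname{Sing}(f).\tag{1.1}$$
This holds for polynomials and for holomorphic germs. Krull's height theorem then gives (0.1).

The next lemma bounds the dimension of a variety using equations that are homogeneous in some of the variables.

**Lemma 1.2.** *Let $Y$ be a variety and $E$ a vector space. Let $C\subseteq Y\times E$ be a closed subset stable under scalar multiplication on $E$, and let $V\subseteq C$ be closed and irreducible. Put $V_0=\{y\in Y\mid (y,0)\in V\}$. Then for every $y\in V_0$,*
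$$\dim V\le\dim V_0+\dim C_y.$$

*Proof.* Since $C_y$ is a cone, there is a linear subspace $L\subseteq E$ of codimension $\dim C_y$ with $L\cap C_y=\{0\}$. As $\mathbb P(L)$ is proper, we have $L\cap C_{y'}\subseteq\{0\}$ for all $y'$ near $y$. Hence $V\cap(Y\times L)$ coincides with $V_0\times\{0\}$ near $(y,0)$. This set is cut out of $V$ by $\dim C_y$ equations, so the claim follows from Krull's height theorem. ∎

### §2. Perverse sheaves and determinantal varieties

This subsection is used only in Section 4. We work with constructible complexes of $\mathbb Q$-vector spaces on complex analytic spaces, with the middle perversity. Thus the constant sheaf on an $N$-dimensional manifold lies in perverse degree $N$. We use the following standard facts, for which see [Di, §5.2]. Let $P\in{}^pD^{\ge t}(Y)$.

* **(P1)** If $U'$ is a manifold of dimension $e$, the pullback of $P$ to $Y\times U'$ lies in ${}^pD^{\ge t+e}$.
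* **(P2)** The restriction of $P$ to the zero set of $k$ holomorphic functions lies in ${}^pD^{\ge t-k}$.
* **(P3)** Direct image under a finite map is $t$-exact.

For $k=1$, property (P2) follows from the triangle $i^*P\to\psi P\to\phi P\xrightarrow{+1}$ and the $t$-exactness of $\psi[-1]$ and $\phi[-1]$. The general case follows by iteration.

**Lemma 2.1.** *Let $\pi\colon Z\to Y$ be a finite surjective holomorphic map, with $Y$ connected and normal. Then $\mathbb Q_Y$ is a direct summand of $\pi_*\mathbb Q_Z$.*

*Proof.* It suffices to split $\mathbb Q_Y\to\pi_*\mathbb Q_Z$ after replacing $Z$ by an irreducible component that maps onto $Y$. Then $\pi$ is a branched covering, of degree $\delta$ say. Since $Y$ is locally irreducible, each $z\in Z$ has a well-defined local degree $m_z$. The formula
$$\operatorname{tr}(s)(y)=\sum_{z\in\pi^{-1}(y)}m_z\,s(z)$$
takes locally constant functions to locally constant functions. The map $\delta^{-1}\operatorname{tr}$ is the required retraction. ∎

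Write $M_n=M_{n,n}$, and let $R_s\subseteq M_n$ be the variety of matrices of rank at most $s$. It is a normal cone of dimension $n^2-(n-s)^2$ (see [BV]), and $\Sigma_n=R_{n-2}$. Let $D_s$ be the intersection homology $\mathscr D$-module of $R_s$. We need the following case of the formula of Raicu–Weyman.

**Theorem 2.2** ([RW, Main Theorem]). *In the Grothendieck group of holonomic $\mathscr D$-modules on $M_n$,*
$$\sum_{j}\big[\mathcal H^j_{\Sigma_n}(\mathcal O_{M_n})\big]\,q^j=\sum_{s=0}^{n-2}[D_s]\,\big(q^4+q^6+\dots+q^{2(n-s)}\big).$$

**Corollary 2.3.** *Put $d=n^2-2n$. The perverse sheaf ${}^p\mathcal H^{d}(\mathbb Q_{\Sigma_n})$ is nonzero and supported at the origin. For $a\ge0$, the truncation ${}^p\tau_{\le d+2a+1}\mathbb Q_{\Sigma_n}$ is supported on $R_a$.*

*Proof.* Under the Riemann–Hilbert correspondence [HTT], the module $\mathcal H^j_{\Sigma_n}(\mathcal O_{M_n})$ corresponds to the Verdier dual of ${}^p\mathcal H^{n^2-j}(\mathbb C_{\Sigma_n})$. Thus perverse degree $d+i$ corresponds to $j=2n-i$. By Theorem 2.2, $D_s$ can occur in this degree only if $2s\le i$, and $D_0$ does occur for $i=0$. ∎

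## 3. Permanental varieties

Throughout this section $\operatorname{char}\Bbbk\ne2$.

### §3. Two identities for bordered matrices

Fix $1\le r<m\le n$ with $r\le n-2$. Write a matrix in $M_{m,n}$ as
$$A=\begin{pmatrix}a&v^{T}\\ u&B\end{pmatrix},\qquad u\in\Bbbk^{m-1},\quad v\in\Bbbk^{n-1},\quad B\in M_{m-1,n-1}.$$
We record subpermanents in the classical way, using the commutative algebra
$$\mathcal A=\Bbbk[x_1,\dots,x_{m-1},y_1,\dots,y_{n-1}]/(x_i^2,\;y_j^2).$$
It has a basis of squarefree monomials $x_Iy_J$. Set
$$\mathbf u=\sum_iu_ix_i,\qquad\mathbf v=\sum_jv_jy_j,\qquad\beta_k=\sum_{|I|=|J|=k}\operatorname{per}(B_{I,J})\,x_Iy_J,$$
with $\beta_0=1$.

**Lemma 3.1.** *If $A\in P_{m,n,r}$, then*
$$\mathbf u\beta_r=0,\qquad\mathbf v\beta_r=0,\qquad a\beta_r+\mathbf u\mathbf v\beta_{r-1}=0.\tag{3.2}$$
*Consequently,*
$$\mathbf u^2\mathbf v\,\beta_{r-1}=0,\qquad\mathbf u\mathbf v^2\beta_{r-1}=0.\tag{3.3}$$

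*Proof.* For $|I|=r+1$ and $|J|=r$, the coefficient of $x_Iy_J$ in $\mathbf u\beta_r$ is
$$\sum_{i\in I}u_i\operatorname{per}(B_{I\setminus i,\,J}).$$
This is the expansion of a subpermanent of $A$ of size $r+1$ that uses the first column but not the first row, so it vanishes. The argument for $\mathbf v\beta_r$ is symmetric.

For $|I|=|J|=r$, the coefficient of $x_Iy_J$ in $a\beta_r+\mathbf u\mathbf v\beta_{r-1}$ is
$$a\operatorname{per}(B_{I,J})+\sum_{i\in I,\,j\in J}u_iv_j\operatorname{per}(B_{I\setminus i,\,J\setminus j}).$$
This is a subpermanent of $A$ of size $r+1$ that uses both the first row and the first column. This proves (3.2).

To obtain (3.3), multiply the third equation of (3.2) by $\mathbf u$, respectively $\mathbf v$, and use the first two. ∎

The equations (3.3) are homogeneous in $(u,v)$, as required in Lemma 1.2. We now bound the cones they define.

**Lemma 3.4.** *Let $\gamma\in\mathcal A$ be nonzero of bidegree $(r-1,r-1)$. Then the cone*
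$$C_\gamma=\{(u,v)\in\Bbbk^{m-1}\times\Bbbk^{n-1}\mid\mathbf u^2\mathbf v\gamma=\mathbf u\mathbf v^2\gamma=0\}$$
*has dimension at most $n+r-2$.*

*Proof.* The projectivizations of these cones form a closed family over the projective space of classes $[\gamma]$. Hence $[\gamma]\mapsto\dim C_\gamma$ is upper semicontinuous. This function is also invariant under the torus rescaling the variables $x_i$ and $y_j$, because that torus acts by automorphisms of $\mathcal A$. The monomials $x_Iy_J$ have distinct weights, so every orbit closure contains the class of a monomial. We may therefore assume that $\gamma=x_Iy_J$, with $|I|=|J|=r-1$.

Let $\bar{\mathbf u}$ and $\bar{\mathbf v}$ be obtained from $\mathbf u$ and $\mathbf v$ by dropping the terms indexed by $I$ and $J$. They have $s=m-r$ and $t=n-r$ coefficients respectively, and $t\ge\max\{s,2\}$. The equations of $C_\gamma$ become
$$\bar{\mathbf u}^2\bar{\mathbf v}=\bar{\mathbf u}\bar{\mathbf v}^2=0.$$
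Since $\bar{\mathbf u}$ and $\bar{\mathbf v}$ involve disjoint sets of variables, one of the following holds:
$$\bar{\mathbf u}=0,\qquad\text{or}\qquad\bar{\mathbf v}=0,\qquad\text{or}\qquad\bar{\mathbf u}^2=\bar{\mathbf v}^2=0.$$
The coefficients of $\bar{\mathbf u}^2$ are the products $2u_iu_k$ with $i<k$ outside $I$. As $2\neq0$, the third case forces each of $\bar{\mathbf u}$ and $\bar{\mathbf v}$ to have at most one nonzero coefficient.

The three loci thus have codimensions $s$, $t$ and $s+t-2$, each of which is at least $s$. Hence $\dim C_\gamma\le(m+n-2)-s=n+r-2$. ∎

### §4. Computation of the dimension

*Proof of Theorem B.* The matrices whose last $m-r$ rows vanish form a linear subspace of $P_{m,n,r}$ of dimension $rn$. We prove the opposite inequality by induction on $r$, for all admissible $m$ and $n$ at once. For $r=0$ the variety is a point.

Let $r\ge1$, and let $V\neq\{0\}$ be an irreducible component of $P_{m,n,r}$. The group of row and column rescalings is connected, so it preserves $V$. After permuting rows and columns, we may assume that some matrix in $V$ has nonzero upper left entry. Rescale that entry to $1$, and then let the scaling factors of all other rows and columns tend to zero. Since $V$ is closed, it contains the matrix with $a=1$, $u=0$, $v=0$, $B=0$.

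Put $V'=V\cap\{a=1\}$. As $V$ is a cone, $V\cap\{a\ne0\}\cong\mathbb G_m\times V'$. So $V'$ is irreducible of dimension $\dim V-1$. We regard it as a closed subset of $Y\times E$, where
$$Y=M_{m-1,n-1},\qquad E=\Bbbk^{m-1}\times\Bbbk^{n-1}.$$
By Lemma 3.1, $V'$ lies in the closed set $C\subseteq Y\times E$ defined by (3.3), which is stable under scalar multiplication on $E$.

The set $V_0=\{B\mid(B,0,0)\in V'\}$ contains $0$. Setting $a=1$ and $u=v=0$ in (3.2) gives $\beta_r=0$, so
$$V_0\subseteq P_{m-1,n-1,r-1}.$$
We distinguish two cases.

*Case 1: $\beta_{r-1}\ne0$ for some $B\in V_0$.* This always happens when $r=1$. Apply Lemma 1.2 at this point $B$. By the induction hypothesis and Lemma 3.4,
$$\dim V\le1+(r-1)(n-1)+(n+r-2)=rn.$$

*Case 2: $\beta_{r-1}=0$ on all of $V_0$.* Then $r\ge2$ and $V_0\subseteq P_{m-1,n-1,r-2}$. Apply Lemma 1.2 at any point of $V_0$, bounding the dimension of the fiber of $C$ by $\dim E\le2(n-1)$. By the induction hypothesis,
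$$\dim V\le1+(r-2)(n-1)+2(n-1)=rn-r+1<rn.$$

In both cases $\dim V\le rn$. ∎

### §5. The singular locus and the strength

*Proof of Corollary C.* The first partial derivatives of $\operatorname{per}_n$ are the subpermanents of size $n-1$, and $\operatorname{per}_n$ lies in the ideal they generate. Thus $\operatorname{Sing}(\operatorname{per}_n)=P_{n,n,n-2}$. By Theorem B this has dimension $n(n-2)$, which proves (1).

For (2), put $n=k+1$, and let $f_1,\dots,f_n$ be the maximal permanents of a generic $(n-1)\times n$ matrix. Their zero set $P_{n-1,n,n-2}$ has dimension $n(n-2)$, hence codimension $n$. So the $f_j$ form a regular sequence, and all components of the zero set have dimension $n(n-2)$.

Appending a row $z$ to such a matrix $A$ gives $\operatorname{per}_n=\sum_jz_jf_j(A)$. Therefore
$$\operatorname{Sing}(\operatorname{per}_n)=\Big\{(A,z)\ \Big|\ f_1(A)=\dots=f_n(A)=0,\ \ \sum_jz_j\,df_j(A)=0\Big\}.$$
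If the $df_j$ were linearly dependent along a whole component of $P_{n-1,n,n-2}$, this set would have dimension at least $n(n-2)+1$, contradicting (1). The complete intersection defined by the $f_j$ is thus generically smooth. Being Cohen–Macaulay, it is reduced. ∎

*Proof of Theorem A.* Row expansion gives $\operatorname{str}(\operatorname{per}_n)\le n$.

By (0.1), every form $f$ of degree $n$ on $M_{n,n}$ with $\operatorname{str}(f)\le n-1$ satisfies $\operatorname{codim}\operatorname{Sing}(f)\le2n-2$. This is a Zariski closed condition on $f$, by semicontinuity of dimension in a family of cones. By Corollary C(1), it fails for $\operatorname{per}_n$. ∎

## 4. The determinant

In this section $\Bbbk=\mathbb C$, and all spaces are complex analytic.

### §6. Systems of equations

We prove Theorem E by induction on the number of equations. The induction introduces auxiliary variables, so we work with a more general notion.

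**Definition 6.1.** Let $n\geq2$. An *$(n,c)$-system* consists of an integer $e\ge0$ and $e+c$ holomorphic germs vanishing at the origin of $M_n\times\mathbb C^e$, whose zero set $W$ satisfies
$$W\subseteq\Sigma_n\times\mathbb C^e\qquad\text{and}\qquad W\cap(\{0\}\times\mathbb C^e)=\{0\}.$$

Fix such a system. By the second condition, there are balls $U\subseteq M_n$ and $U'\subseteq\mathbb C^e$ about the origin such that the projection
$$\pi\colon W\to U$$
of the representative $W\subseteq U\times U'$ is finite. Its image lies in $\Sigma_n$, so $n^2-c\le\dim W\le n^2-4$. In particular,
$$c\ge4.\tag{6.2}$$

We define the *reach* of the system to be the largest integer $a$ with $R_a\cap U\subseteq\pi(W)$. It satisfies $0\le a\le n-2$. Each $R_s\cap U$ is connected and normal, hence irreducible. It follows that
$$\dim\pi^{-1}(R_{a+1})<\dim R_{a+1}.\tag{6.3}$$

### §7. Bounding the reach via local cohomology

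**Proposition 7.1.** *If an $(n,c)$-system has reach $a$ and $2n>c$, then $2a+3\le c$.*

*Proof.* Put $\mathcal W=\pi_*\mathbb Q_W$. For a constructible complex $P$ on $U$, the projection formula gives $P\otimes\mathcal W\cong\pi_*\pi^*P$. The complex $\pi^*P$ is obtained by pulling $P$ back to $U\times U'$ and restricting to the zero set of $e+c$ functions. By (P1)–(P3),
$$P\in{}^pD^{\ge t}\quad\Longrightarrow\quad P\otimes\mathcal W\in{}^pD^{\ge t-c}.\tag{7.2}$$
In particular, $\mathcal W\in{}^pD^{\ge n^2-c}$.

Let $K=\mathbb Q_{\Sigma_n\cap U}$ and $d=n^2-2n$. Consider the truncation triangle
$$K'\to K\to K''\xrightarrow{+1},\qquad K'={}^p\tau_{\le d+2a+1}K,\qquad K''={}^p\tau_{\ge d+2a+2}K.$$
Since $\mathcal W$ is supported on $\Sigma_n$, we have $K\otimes\mathcal W=\mathcal W$. Tensoring the triangle with $\mathcal W$ therefore gives an exact sequence
$${}^p\mathcal H^{d-1}(K''\otimes\mathcal W)\to{}^p\mathcal H^{d}(K'\otimes\mathcal W)\to{}^p\mathcal H^d(\mathcal W).$$
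The right-hand term vanishes, because $2n>c$ means $d<n^2-c$.

The middle term is nonzero. Indeed, $\pi$ is finite and surjective over $R_a\cap U$. By Lemma 2.1, the constant sheaf is a direct summand of $\mathcal W|_{R_a\cap U}$. By Corollary 2.3, $K'$ is supported on $R_a$, so $K'$ is a direct summand of $K'\otimes\mathcal W$. The same corollary gives ${}^p\mathcal H^d(K')={}^p\mathcal H^d(K)\ne0$.

Hence the left-hand term is nonzero. Applying (7.2) to $K''$, we obtain $d-1\ge d+2a+2-c$, which is the assertion. ∎

### §8. Passing to a normal slice

Normal slices are used by Dirks–Olano–Raychaudhury [DOR] to bound the local cohomological defect along a stratum. Here we slice at a point of the first rank stratum that $W$ fails to cover, and this lowers $c$.

**Proposition 8.1.** *If an $(n,c)$-system has reach $a$ and $2(n-a)-1>c$, then there exists an $(n-a-1,\,c-1)$-system.*

*Proof.* Put $t=\dim R_{a+1}$ and $Z=\pi^{-1}(R_{a+1})$. The set $Z$ contains the origin and is cut out of $(R_{a+1}\cap U)\times U'$ by $e+c$ equations. Together with (6.3), this gives
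$$t-c\le\dim Z\le t-1.$$
On the other hand,
$$\dim\pi^{-1}(R_a)\le\dim R_a=t-\big(2(n-a)-1\big)<t-c.$$
So there is a point $w\in Z$ whose image has rank exactly $a+1$. This image lies in $\Sigma_n$, so $n'=n-a-1$ is at least $2$.

After permuting rows and columns, the matrices near $\pi(w)$ have the form
$$\begin{pmatrix}A_{11}&A_{12}\\A_{21}&A_{22}\end{pmatrix},$$
with $A_{11}$ invertible of size $a+1$. The Schur complement $S=A_{22}-A_{21}A_{11}^{-1}A_{12}\in M_{n'}$ has the same corank as the whole matrix. Its entries, together with the $t$ entries of $A_{11},A_{12},A_{21}$, are local coordinates on $M_n$.

After a translation, we may thus identify the germ of $M_n\times\mathbb C^e$ at $w$ with the germ of $M_{n'}\times\mathbb C^{t+e}$ at the origin, in such a way that
$$W\subseteq\Sigma_{n'}\times\mathbb C^{t+e},\qquad W\cap(\{0\}\times\mathbb C^{t+e})=Z.$$
Since $\dim Z\le t-1$, a general linear subspace $L\subseteq\mathbb C^{t+e}$ of dimension $e+1$ meets the germ of $Z$ only at the origin. Restrict the $e+c=(e+1)+(c-1)$ given functions to $M_{n'}\times L$. The result is an $(n',c-1)$-system. ∎

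**Proposition 8.2.** *If an $(n,c)$-system exists, then $n\le\nu(c):=\lfloor(c-1)^2/4\rfloor$.*

*Proof.* We use induction on $c$. By (6.2), there are no systems with $c<4$. For $c\ge4$, put $b=\lfloor(c-1)/2\rfloor$. Since $\nu(c)=b\,\lceil(c-1)/2\rceil$, we have
$$\nu(c)\ge\lfloor c/2\rfloor,\qquad\nu(c)\ge2b,\qquad\nu(c)=\nu(c-1)+b.$$

If $2n\le c$, the first inequality gives the claim. Otherwise, Proposition 7.1 shows that the reach satisfies $a\le b-1$.

If $2(n-a)-1\le c$, then $n-a\le b+1$, and so $n\le2b\le\nu(c)$.

In the remaining case, Proposition 8.1 and the induction hypothesis give $n-a-1\le\nu(c-1)$. Hence $n\le\nu(c-1)+b=\nu(c)$. ∎

*Proof of Theorem E.* The given germs form an $(n,c)$-system with $e=0$, so Proposition 8.2 applies. ∎

*Proof of Theorem D.* By (1.1), the $2r$ germs $g_i,h_i$ satisfy the hypothesis of Theorem E. Therefore $n\le\lfloor(2r-1)^2/4\rfloor=r(r-1)$. ∎

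## 5. Examples

### §9. The hafnian

The hafnian of a symmetric $2n\times2n$ matrix with zero diagonal is
$$\operatorname{haf}_{2n}=\sum_{\mu}\ \prod_{\{i,j\}\in\mu}x_{ij},$$
where $\mu$ runs over the perfect matchings of $\{1,\dots,2n\}$. The method of Section 3 determines its strength as well.

**Proposition 9.1.** *Assume $\operatorname{char}\Bbbk\ne2,3$ and $n\ge2$. Then $\operatorname{Sing}(\operatorname{haf}_{2n})$ has codimension $4n-2$, and $\operatorname{str}(\operatorname{haf}_{2n})=2n-1$.*

We first replace the computation in Lemma 3.4.

**Lemma 9.2.** *Assume $\operatorname{char}\Bbbk\ne2,3$ and $s\ge4$. The pairs of linear forms $\mathbf u,\mathbf v$ in $\Bbbk[x_1,\dots,x_s]/(x_i^2)$ with $\mathbf u^2\mathbf v=\mathbf u\mathbf v^2=0$ form a set of dimension at most $s$.*

*Proof.* Stratify by the support of $\mathbf u$. A support of size $k$ contributes $k$ parameters. To find the possible $\mathbf v$, we rescale and permute the variables so that $\mathbf u=x_1+\dots+x_k$.

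* If $k=0$, then $\mathbf v$ is arbitrary. The stratum has dimension $s$.
* If $k=1$, then at most one of $v_2,\dots,v_s$ is nonzero. The dimension is $3$.
* If $k=2$, then $v_j=0$ for $j>2$. The dimension is $4$.
* If $k=3$, then $v_j=0$ for $j>3$, and $v_1+v_2+v_3=v_1v_2+v_1v_3+v_2v_3=0$. The dimension is $4$.
* If $k\ge4$, then $v_j=0$ for $j>k$, and any three of $v_1,\dots,v_k$ sum to zero. So these coefficients are all equal, and they vanish because $3\ne0$. The dimension is $k$. ∎

*Proof of Proposition 9.1.* Let $H_{N,r}$ be the set of symmetric $N\times N$ matrices with zero diagonal whose principal subhafnians of size $2r+2$ vanish. We show by induction on $r$ that
$$\dim H_{N,r}\le r(N-1)\qquad\text{for }N\ge2r+4.\tag{9.3}$$
The case $r=0$ is clear.

Let $r\geq1$, and let $V\ne\{0\}$ be a component. It is stable under the rescalings $x_{ij}\mapsto t_it_jx_{ij}$. As in §4, we may assume that $V$ contains the matrix whose only nonzero entries are $x_{12}=x_{21}=1$.

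Write $a=x_{12}$. Let $u,v\in\Bbbk^{N-2}$ be the remaining parts of the first two rows, and let $B$ be the complementary principal block. In $\Bbbk[x_1,\dots,x_{N-2}]/(x_i^2)$, put
$$\mathbf u=\sum_i u_ix_i,\qquad \mathbf v=\sum_i v_ix_i,\qquad\beta_k=\sum_{|I|=2k}\operatorname{haf}(B_I)\,x_I.$$
Expanding the subhafnians that use one or both of the first two indices gives (3.2), and hence (3.3).

If $\beta_{r-1}\ne0$, degenerate it to a monomial as in Lemma 3.4, and apply Lemma 9.2 with $s=N-2r$. This shows that the cone defined by (3.3) has dimension at most
$$2(2r-2)+(N-2r)=N+2r-4.$$
Define $V_0$ as in §4, so that $V_0\subseteq H_{N-2,r-1}$. If $\beta_{r-1}\neq0$ somewhere on $V_0$, Lemma 1.2 gives
$$\dim V\le1+(r-1)(N-3)+(N+2r-4)=r(N-1).$$
Otherwise $r\ge2$ and $V_0\subseteq H_{N-2,r-2}$, so
$$\dim V\le1+(r-2)(N-3)+2(N-2)=r(N-3)+3<r(N-1).$$
This proves (9.3).

Now $\operatorname{Sing}(\operatorname{haf}_{2n})=H_{2n,n-2}$ lies in a space of dimension $n(2n-1)$. By (9.3), its codimension is at least $2(2n-1)$. Expansion along the first index gives $\operatorname{str}(\operatorname{haf}_{2n})\le2n-1$. By (0.1), both inequalities are equalities. ∎

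### §10. The hypotheses and the remaining gap

**Example 10.1.** For a generic $4\times4$ matrix, put
$$\omega_{ij}=x_{1i}x_{2j}-x_{1j}x_{2i}+x_{3i}x_{4j}-x_{3j}x_{4i}.$$
The identity $\operatorname{Pf}(X^TJX)=\det X$, for the standard symplectic matrix $J$, reads
$$\det\nolimits_4=\omega_{12}\omega_{34}-\omega_{13}\omega_{24}+\omega_{14}\omega_{23}$$
(compare [LM]). In characteristic two the permanent equals the determinant, so Theorem A fails there for $n=4$. Theorem B fails as well, since $P_{m,n,r}$ is then a determinantal variety of dimension $r(m+n-r)$.

**Remark 10.2.** The matrices whose first two columns vanish form a subspace of $\Sigma_n$ defined by $2n$ equations. The least possible $c$ in Theorem E therefore lies between $2\sqrt n+1$ and $2n$. We do not know its order of growth. A linear lower bound for it would give a linear lower bound for $\operatorname{str}(\det_n)$ for all $n$.
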